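\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Analytic metrics and many critical points]{Eigenfunctions of real-analytic metrics\\ with arbitrarily fast growth\\ of the number of critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be an arbitrary growth rate. We construct a real-analytic metric on $\Sp^3$, as close as we wish to a round one, and a sequence of its eigenvalues $\lambda_k\to\infty$ with the following properties. One eigenfunction with eigenvalue $\lambda_k$ has at least $\Phi(\lambda_k)$ nondegenerate local maxima, and another has a smooth nodal surface of total genus at least $\Phi(\lambda_k)$. It follows that, in every dimension $d\ge3$, eigenfunctions of analytic metrics obey no asymptotic bound of B\'ezout or Milnor type. We also show that no asymptotic version of Courant's theorem holds for sums of eigenfunctions on analytic surfaces.
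\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A guiding principle of spectral geometry is that a solution of
\begin{equation}\label{E}
-\Delta_g u=\lambda u\qquad\hbox{on }\mathcal M,
\end{equation}
where $(\mathcal M,g)$ is a closed $d$-dimensional Riemannian manifold, resembles a polynomial of degree $\sqrt\lambda$. This paper examines the principle for the number of critical points of $u$ and for the topology of its level sets, when $g$ is real-analytic.

We first recall what is known. On round spheres and flat tori the eigenfunctions are polynomials. The theorems of B\'ezout and Milnor \cite{mi} then bound by $C\lambda^{d/2}$ the number of nondegenerate critical points, the Betti numbers of the level sets, and the number of transverse common zeros of $d$ eigenfunctions. Arnold asked for extensions of such results to general eigenfunctions \cite[Problem 2003-10]{ar}. For any metric, Courant's theorem and Weyl's law give the same bound for the number of nodal domains. The corresponding assertion for linear combinations of eigenfunctions is known as the Courant--Herrmann conjecture.

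For $C^\infty$ metrics, only Courant's bound survives. Enciso and Peralta-Salas \cite{eps} showed that, for $d\ge3$, a suitable metric gives the first nonconstant eigenfunction a prescribed nodal hypersurface, or as many critical points as desired. For examples on surfaces see \cite{bch,zh}. Buhovsky, Logunov and Sodin \cite{bls} found a smooth metric on $\T^2$ for which infinitely many eigenfunctions have infinitely many isolated critical points, or a level set with infinitely many components. The bounds are restored if one ignores small oscillations, see \cite{ps,bpp}.

Real-analytic metrics are the natural setting for the comparison with polynomials. For them Donnelly and Fefferman \cite{df} proved that the nodal volume is of order $\sqrt\lambda$. Moreover, all the counts above are finite, so the examples of \cite{bls} cannot be analytic. Those of \cite{eps,bch,zh} can be approximated by analytic ones, but each involves finitely many eigenvalues and says nothing about growth. These works therefore leave open the following question.

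\smallskip
\emph{For a fixed real-analytic metric, are the number of isolated critical points of an eigenfunction and the Betti numbers of its level sets $O(\lambda^{d/2})$? If not, do they obey some weaker asymptotic bound?}
\smallskip

To our knowledge no such bound had been proved or disproved. We show that none holds if $d\ge3$, even for positively curved metrics. From now on $\Phi:[0,\infty)\to[1,\infty)$ is an arbitrary nondecreasing function. The \emph{total genus} of a closed orientable surface is the sum of the genera of its components. A common zero of several functions is \emph{transverse} if their differentials are linearly independent there.

\begin{theorem}\label{T1}
Every $C^\infty$ neighborhood of a round metric on $\Sp^3$ contains a real-analytic metric $g$ with the following property. There are eigenvalues $\lambda_k\to\infty$ and Morse functions $u_k,v_k$ solving \eqref{E} with $\lambda=\lambda_k$, such that:
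\begin{itemize}
\item[a)] The function $v_k$ has at least $\Phi(\lambda_k)$ nondegenerate local maxima, lying in distinct connected components of $\{v_k>1\}$.
\item[b)] Zero is a regular value of $u_k$, and the surface $\{u_k=0\}$ has total genus at least $\Phi(\lambda_k)$.
\item[c)] The function $u_k$ and two further eigenfunctions with eigenvalue $\lambda_k$ have at least $\Phi(\lambda_k)$ transverse common zeros.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C1}
For every $d\ge3$ there are a closed real-analytic Riemannian manifold of dimension $d$ and numbers $\lambda_k\to\infty$ such that each of the following quantities is at least $\Phi(\lambda_k)$ for suitable eigenfunctions with eigenvalues at most $\lambda_k$: the number of nondegenerate local maxima, the number of components of a superlevel set, the first Betti number of a regular nodal set, and the number of transverse common zeros of $d$ eigenfunctions.
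\end{corollary}

Dimension three is optimal for b), since on a surface Courant's theorem shows that a regular nodal set consists of $O(\lambda)$ circles. Statement a) says that $v_k-1$, a sum of two eigenfunctions, has at least $\Phi(\lambda_k)$ nodal domains. If more summands are allowed, this happens already on surfaces. On a circle it is excluded by Sturm's theorem.

\begin{theorem}\label{T2}
There are a real-analytic metric on $\T^2$ and numbers $\lambda_k\to\infty$ such that, for every $k$, some linear combination of eigenfunctions with eigenvalues at most $\lambda_k$ has at least $\Phi(\lambda_k)$ nodal domains.
\end{theorem}

We do not decide the question about critical points of a single eigenfunction when $d=2$. We also point out that the eigenvalues in Theorem \ref{T1} are multiple.

Our starting point is a device of Gladiali and Grossi \cite{gg}, in the form used by Enciso, Gladiali and Grossi \cite{egg}. The torsion function of a cylinder has a line of critical points. Those authors add to it a small multiple of $\operatorname{Re}\prod_i(z^2-\xi_i^2)$, which breaks the line into nondegenerate critical points, and then fit the domain to the new function. The number of roots $\xi_i$ is unrestricted, however small the change of the geometry must be. We use the same polynomial on an eigenfunction with a curve of critical points, and we fit the metric to the result. The number of roots is chosen \emph{after} the eigenvalue.

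To repeat this infinitely often on one analytic metric, we must overcome two obstacles.
\begin{itemize}
\item A new curve of critical points is needed at each step. It must be produced by an arbitrarily small change of the metric, on a complex neighborhood that does not shrink.
\item Each step must preserve exactly the multiple eigenvalues created before.
\end{itemize}
We use metrics adapted to the Hopf fibration, for which the spherical harmonics of $\Sp^2$ always remain eigenfunctions (cf.\ \cite{bb}). A second family of eigenfunctions is governed by an ordinary differential equation that depends on the metric. If its solution is a polynomial of low enough degree, a spherical harmonic cancels it along a great circle, which becomes a critical curve. We prove that this occurs densely, by approximating with polynomials whose zeros lie on a circle, an idea going back to MacLane \cite{ml} and Korevaar \cite{ko}.

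Superposing ever smaller polynomials of ever larger degree is a known way of violating B\'ezout bounds for analytic functions \cite{cs,gkp}, including harmonic ones \cite{st}. Alternately creating and breaking a degenerate curve is how Asaoka \cite{as} obtains fast growth of periodic points in analytic dynamics.

Section \ref{s2} introduces the metrics. Section \ref{s3} breaks a critical curve, and Section \ref{s4} contains the density result. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{s5}, and Theorem \ref{T2} in Section \ref{s6}.

\section{Results on $\Sp^3$}\label{s2}

On $\Sp^3\subset\C^2$ we use the Euler angles
\[
z_1=\cos\tfrac\theta2\,e^{i(\psi+\varphi)/2},\qquad z_2=\sin\tfrac\theta2\,e^{i(\psi-\varphi)/2},\qquad x:=\cos\theta=|z_1|^2-|z_2|^2 .
\]
The Hopf map sends this point to $(\sin\theta\cos\varphi,\sin\theta\sin\varphi,x)\in\Sp^2$. We identify functions on $\Sp^2$ with their pullbacks. The round metric of radius $2$ is
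\[
g_0=d\theta^2+\sin^2\theta\,d\varphi^2+(d\psi+x\,d\varphi)^2 ,
\]
and $d\psi+x\,d\varphi$ is an analytic one-form on all of $\Sp^3$.

Let $D=\{x\in\C:|x|\le2\}$. Let $\cA$ be the real Banach space of even continuous functions on $D$ that are holomorphic in the interior and real on $[-2,2]$, with the supremum norm. Set
\[
\cU:=\Big\{q\in\cA:\ 0<q(0)<1,\ \ \|q-q(0)\|<\frac{q(0)}{10}\Big\}.
\]
This set is open and contains the small positive constants. For $q\in\cU$ put
\begin{equation}\label{S}
c:=q(0),\qquad \tilde q:=\frac{q-c}{x^2},\qquad S:=\sqrt{1+(1-x^2)\tilde q}.
\end{equation}
By the maximum principle, $|(1-x^2)\tilde q|\le\frac54\|q-c\|<\frac18$ on $D$. Hence $S\in\cA$ and $\operatorname{Re}S>0$. We define
\[
g_q:=d\theta^2+\sin^2\theta\,d\varphi^2+\frac1{1+c}\big(d\psi+xS(x)\,d\varphi\big)^2 .
\]
The form
\[
(xS-x)\,d\varphi=\frac{x\tilde q}{1+S}\,\sin^2\theta\,d\varphi
\]
is analytic on $\Sp^2$. Therefore $g_q$ is a real-analytic Riemannian metric on $\Sp^3$, and $g_q\to g_0$ in $C^\infty$ as $\|q\|\to0$. Its Laplacian is
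\begin{equation}\label{lap}
\Delta_{g_q}=\mathcal L+\frac{(\partial_\varphi-xS\,\partial_\psi)^2}{1-x^2}+(1+c)\,\partial_\psi^2,\qquad \mathcal L:=\partial_x(1-x^2)\partial_x .
\end{equation}

On functions independent of $\psi$ this is the Laplacian of the unit sphere $\Sp^2$. So, for every $q\in\cU$, the spherical harmonics of degree $K$ on $\Sp^2$ are eigenfunctions of $g_q$ with eigenvalue $K(K+1)$. Their values on a meridian can be prescribed.

\begin{lemma}\label{L1}
Let $K$ be even and $\lambda=K(K+1)$. To each even real polynomial $p$ of degree at most $K$ one can assign, linearly in $p$, a spherical harmonic $Y_p(x,\varphi)$ of degree $K$ that is even in $\varphi$ and satisfies
\begin{equation}\label{Y}
Y_p(x,0)=p(x),\qquad -\partial_\varphi^2Y_p(x,0)=(1-x^2)(\mathcal L+\lambda)p(x).
\end{equation}
\end{lemma}
\begin{proof}
For $p=\sum p_ix^{2i}$ let $\hat p(X_1,X_3)=\sum p_iX_3^{2i}(X_1^2+X_3^2)^{K/2-i}$. The polynomial
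\[
\sum_{j\ge0}\frac{(-1)^jX_2^{2j}}{(2j)!}\,\Delta^j\hat p
\]
is harmonic in $\R^3$, homogeneous of degree $K$ and even in $X_2$. Let $Y_p$ be its restriction to $\Sp^2$. The first identity is clear, and the second is the eigenvalue equation at $\varphi=0$.
\end{proof}

The second family of eigenfunctions has the form
\[
(2z_1z_2)^nf(x)=h(x)e^{in\psi},\qquad h=(1-x^2)^{n/2}f,\qquad n\ge2 .
\]
By \eqref{S} we have $\frac{x^2S^2}{1-x^2}+1+c=\frac1{1-x^2}+q$. Thus, by \eqref{lap}, equation \eqref{E} becomes
\begin{equation}\label{h}
(\mathcal L+\lambda)h=n^2\Big(\frac1{1-x^2}+q\Big)h,
\end{equation}
or equivalently
\begin{equation}\label{f}
-(1-x^2)f''+2(n+1)xf'+n(n+1)f+n^2qf=\lambda f .
\end{equation}
The operator on the left of \eqref{f} is a bounded perturbation of the Gegenbauer operator. It is self-adjoint with compact resolvent in $L^2\big((-1,1),(1-x^2)^ndx\big)$. Its lowest eigenvalue $\Lambda_n(q)$ is simple, with an eigenfunction $f_{n,q}$ that is even and positive in $(-1,1)$. We normalize it by $f_{n,q}(0)=1$ and write $h_{n,q}=(1-x^2)^{n/2}f_{n,q}$.

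\begin{lemma}\label{L2}
Let $n\ge2$ and $q\in\cU$.
\begin{itemize}
\item[i)] The function $f_{n,q}$ is analytic and positive on $[-1,1]$. In particular $h_{n,q}\cos n\psi$ and $h_{n,q}\sin n\psi$ are eigenfunctions of $g_q$ with eigenvalue $\Lambda_n(q)$.
\item[ii)] The map $\Lambda_n$ is smooth and $n^2$-Lipschitz, and
\[
d\Lambda_n(q)[\dot q]=n^2\,\frac{\int_{-1}^1\dot q\,h_{n,q}^2\,dx}{\int_{-1}^1h_{n,q}^2\,dx}.
\]
\item[iii)] The map $q\mapsto h_{n,q}$ is continuous with values in $C^2([0,\frac12])$.
\end{itemize}
\end{lemma}
\begin{proof}
The points $\pm1$ are regular singular points of \eqref{f}, with exponents $0$ and $-n$. Solutions with exponent $-n$ do not belong to the weighted $L^2$ space, which gives i). Statement ii) follows from the Rayleigh quotient and the perturbation theory of a simple eigenvalue. Statement iii) is the continuous dependence on $(q,\lambda)$ of the solution of \eqref{f} with $f(0)=1$ and $f'(0)=0$.
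\end{proof}

Equation \eqref{f} can be solved for $q$, and this lets us fit the metric to a function. Call a polynomial $f$ \emph{admissible} if it is real and even, has no zeros in $D$, and $f(0)>0$. For such $f$ we set
\begin{equation}\label{Q}
\cQ_{n,\lambda}[f]:=\frac1{n^2}\Big(\lambda-n(n+1)+\frac{(1-x^2)f''-2(n+1)xf'}{f}\Big)\in\cA .
\end{equation}
If $q=\cQ_{n,\lambda}[f]$ lies in $\cU$, then $f$ is a positive eigenfunction of \eqref{f}. Hence
\begin{equation}\label{fit}
\Lambda_n(q)=\lambda\qquad\hbox{and}\qquad f_{n,q}=f/f(0).
\end{equation}

\section{The splitting of a critical curve}\label{s3}

We work in the coordinate box $\mathcal R=\{(x,\varphi,\psi)\in[0,\frac12]\times[-1,1]^2\}\subset\Sp^3$.

\begin{definition}\label{rich}
A pair $(u,v)\in C^2(\mathcal R)^2$ is \emph{$N$-rich} if:
\begin{itemize}
\item[R1)] There are $N$ closed boxes in $\mathcal R$ with disjoint interiors such that $v<1$ on their boundaries and, in each of them, $v$ has a nondegenerate local maximum with value larger than $1$.
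\item[R2)] There are $N$ loops in $\{u>0\}$ and $N$ loops in $\{u<0\}$ whose matrix of linking numbers is invertible.
\item[R3)] The function $u(\cdot,0,0)$ has at least $N$ simple zeros in $(0,\frac12)$.
\end{itemize}
We denote by $\mathcal O(n,K,N)$ the set of $q\in\cU$ for which there is an $N$-rich pair of functions in the linear span of $h_{n,q}\cos n\psi$ and the spherical harmonics of degree $K$.
\end{definition}

Conditions R1)--R3) are open in $C^2(\mathcal R)^2$. By Lemma \ref{L2} iii), the set $\mathcal O(n,K,N)$ is open in $\cA$. The next statement is our version of the construction in \cite{gg,egg}. Note that $N$ is unrelated to $n$ and $K$.

\begin{proposition}\label{P1}
Let $2\le n\le K$ be even, $\lambda=K(K+1)$ and $N\ge1$. Let $\mathcal F$ be a compact set of admissible polynomials of degree at most $K-n$, with $\cQ_{n,\lambda}[f]\in\cU$ for all $f\in\mathcal F$. Then there are an even real polynomial $T$ and $\e_0>0$ such that $f+\e T$ is admissible and
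\[
\cQ_{n,\lambda}[f+\e T]\in\mathcal O(n,K,N)\qquad\hbox{for all }f\in\mathcal F,\ 0<\e<\e_0 .
\]
\end{proposition}
\begin{proof}
Choose $0<\xi_0<\dots<\xi_{2N+2}<\frac12$ and set
\[
T(x):=\pm\prod_{i=0}^{2N+2}(x^2-\xi_i^2),\qquad F:=(1-x^2)^{n/2}\,T .
\]
All roots of $F$ are real, so $(F'/F)'<0$ between them. Thus $F$ has exactly one critical point $y_i$ in $(\xi_{i-1},\xi_i)$, and it is nondegenerate. We fix the sign of $T$ so that $y_i$ is a positive maximum for odd $i$ and a negative minimum for even $i$.

For small $\e$, uniformly in $f\in\mathcal F$, the polynomial $f+\e T$ is admissible and $q_\e:=\cQ_{n,\lambda}[f+\e T]$ lies in $\cU$. Put $h=(1-x^2)^{n/2}f$, an even polynomial of degree at most $K$. By \eqref{fit}, $h+\e F$ is a multiple of $h_{n,q_\e}$. Let $Y_1$ and $Y_h$ be the harmonics given by Lemma \ref{L1} for $p=1$ and $p=h$, and define
\[
A:=1-Y_1,\qquad B:=h-Y_h,\qquad C:=(h+\e F)(1-\cos n\psi).
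\]
The functions $A(x,\varphi)$ and $B(x,\varphi)$ do not depend on $\e$, are even in $\varphi$, and vanish at $\varphi=0$. By \eqref{Y} and \eqref{h}, for $x\in[0,\frac12]$,
\[
\partial_\varphi^2A(x,0)=\lambda(1-x^2)>0,\qquad
\partial_\varphi^2B(x,0)=n^2\big(1+(1-x^2)\cQ_{n,\lambda}[f]\big)h>0 .
\]
By compactness there are $b,\delta\in(0,1)$, independent of $f$ and of small $\e$, such that
\begin{equation}\label{ABC}
A\ge b\varphi^2,\qquad b\varphi^2\le B\le\varphi^2/b,\qquad C\ge b\psi^2
\end{equation}
for $x\in[0,\frac12]$ and $|\varphi|,|\psi|\le\delta$. Let $\beta=b^2/2$, so that $A-\beta B\ge b\varphi^2/2$ there. We take $\e$ so small that $\e|F|<b\delta^2$ on $[0,\frac12]$, and we claim that
\begin{align*}
u&:=(h+\e F)\cos n\psi-Y_h=\e F+B-C,\\
v&:=Y_1+\beta u=1+\beta\e F-(A-\beta B)-\beta C
\end{align*}
form an $N$-rich pair.

\emph{Proof of R1).} For $i=1,\dots,N$ take the box $[y_{2i},y_{2i+2}]\times[-\delta,\delta]^2$. On the two faces where $x$ is constant, $v<1$ because $F<0$. On the other faces, $v<1$ by \eqref{ABC} and the choice of $\e$. At $(y_{2i+1},0,0)$ we have $v>1$. Since $v$ is even in $\varphi$ and in $\psi$ separately, this is a critical point with diagonal Hessian. The diagonal entries are $\beta\e F''(y_{2i+1})<0$, a number at most $-b$, and a number at most $-2\beta b$.

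\emph{Proof of R2).} For $i,j=1,\dots,N$ consider the rectangles
\[
R_i^+=[y_{2i-1},y_{2i+1}]\times[-\delta,\delta]\times\{0\},\qquad
R_j^-=[y_{2j},y_{2j+2}]\times\{0\}\times[-\delta,\delta].
\]
We have $u=\e F+B>0$ on the loop $\partial R_i^+$, and $u=\e F-C<0$ on the loop $\partial R_j^-$. The latter loop crosses the plane $\psi=0$ transversally, at $(y_{2j},0,0)$ and $(y_{2j+2},0,0)$ only. Among the points $(y_{2m},0,0)$, the rectangle $R_i^+$ contains only the one with $m=i$. So the linking number of $\partial R_i^+$ and $\partial R_j^-$ is $\pm1$ if $i\in\{j,j+1\}$ and $0$ otherwise. This matrix is triangular and invertible.

\emph{Proof of R3).} The $\xi_i$ are simple zeros of $u(\cdot,0,0)=\e F$.
\end{proof}

\section{The density of polynomial ground states}\label{s4}

To apply Proposition \ref{P1} near a given $q\in\cU$ we need a polynomial ground state of degree at most $K-n$, where $K$ will be about $n\sqrt{1+c}$. The next lemma provides the required control of the degree. It only involves the norm on $D$, so the disk $D$ never has to shrink.

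\begin{lemma}\label{L3}
Let $w\in\cA$ with $w(0)=0$, let $\kappa>2\|w\|$, and let $\tau>0$. There are an admissible polynomial $P$ and an integer $M\ge1$ such that
\[
\deg P\le\kappa M,\qquad \Big\|\frac{xP'}{MP}-w\Big\|<\tau .
\]
\end{lemma}
\begin{proof}
Fix $\kappa'\in(2\|w\|,\kappa)$. Replacing $w(x)$ by $w(sx)$ with $s<1$ close to $1$, we may assume that $w$ is holomorphic near a disk $\{|x|\le R\}$ with $R>2$, and that $2|w|<\kappa'$ on this disk. Expanding $\frac x{x-\zeta}=-\sum_{k\ge1}(x/\zeta)^k$, we find
\[
w(x)=\frac1{2\pi}\int_0^{2\pi}\frac{x}{x-\zeta}\,\big(\kappa'-2\operatorname{Re}w(\zeta)\big)\,dt,\qquad \zeta=Re^{it},\ x\in D .
\]
The measure $(\kappa'-2\operatorname{Re}w)\,dt/2\pi$ is positive, has mass $\kappa'$, and is invariant under $\zeta\mapsto-\zeta$ and $\zeta\mapsto\bar\zeta$. Take a Riemann sum with these symmetries, and replace its weights by nearby positive rationals $m_\zeta/M$ with the same symmetries. In this way $w$ is approximated uniformly on $D$ by
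\[
\sum_\zeta\frac{m_\zeta}M\,\frac x{x-\zeta},\qquad\hbox{with }\ \sum_\zeta m_\zeta\le\kappa M .
\]
This sum equals $xP'/(MP)$ for $P=\prod_\zeta(1-x/\zeta)^{m_\zeta}$.
\end{proof}

We can now carry out one step of the construction, while keeping finitely many eigenvalues fixed.

\begin{proposition}\label{P2}
Let $q\in\cU$, let $\mathcal V\subset\cU$ be an open neighborhood of $q$, and let $2\le n_1<\dots<n_j$ be integers, where $j\ge0$. There are even integers $2\le n\le K$, with $n$ larger than all the $n_l$, and $q^*\in\mathcal V$ such that, for $\lambda=K(K+1)$ and $N=\lceil\Phi(\lambda)\rceil$,
\[
q^*\in\mathcal O(n,K,N),\qquad\Lambda_n(q^*)=\lambda,\qquad\Lambda_{n_l}(q^*)=\Lambda_{n_l}(q)\quad(l=1,\dots,j).
\]
\end{proposition}
\begin{proof}
On the subspace $\{w\in\cA:w(0)=0\}$ consider the continuous quadratic map
\[
G(w):=\frac{1-x^2}{x^2}\,w^2-2w .
\]
With the notation \eqref{S}, let $w:=-(q-c)/(1+S)$. Then $(1-x^2)w/x^2=1-S$, and therefore
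\begin{equation}\label{G}
q=c+G(w),\qquad dG(w)[\dot w]=-2S\dot w,\qquad\|w\|\le\|q-c\|<\frac c{10}.
\end{equation}
Write $\Theta(q'):=\big(\Lambda_{n_l}(q')-\Lambda_{n_l}(q)\big)_{l=1}^j\in\R^j$.

\emph{Step 1: parameters that control $\Theta$.} If $j=0$ we skip this step and take $Z_t=1$, $M'=1$ and $\mathcal B=\{0\}$ below. Otherwise, we claim that the vectors $d\Theta(q)[Sx^{2i}]$, $i\ge1$, span $\R^j$. If they did not, by Lemma \ref{L2} ii) some nontrivial combination $H=\sum_l\gamma_lh_{n_l,q}^2$ would satisfy
\[
\int_{-1}^1x^{2i}SH\,dx=0\qquad\hbox{for all }i\ge1 .
\]
The even continuous function $x^2SH$ would then be orthogonal to all polynomials, so $H=0$. This is impossible, because by Lemma \ref{L2} i) the function $h_{n_l,q}^2$ vanishes at $x=1$ to order exactly $n_l$.

Choose $i_1,\dots,i_j$ for which these vectors form a basis, and an integer $M'$ with $2\max_l i_l\le cM'/20$. For small $t\in\R^j$ set
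\[
Z_t:=1+\sum_{l=1}^jt_lx^{2i_l},\qquad w_t:=w+\frac{xZ_t'}{M'Z_t},\qquad q_t:=c+G(w_t).
\]
By \eqref{G}, the map $t\mapsto\Theta(q_t)$ vanishes at $0$ and has invertible differential there. Fix a small closed ball $\mathcal B\subset\R^j$ centered at $0$ on which this map is a diffeomorphism onto its image, $Z_t$ is admissible and $q_t\in\mathcal V$. Since $\Theta$ is Lipschitz and the Brouwer degree is stable, there is $\tau_0>0$ with the following property:
\begin{itemize}
\item[$(*)$] If $t\mapsto q'_t\in\cA$ is continuous on $\mathcal B$ and $\max_t\|q_t'-q_t\|<\tau_0$, then $q'_t\in\mathcal V$ for all $t$, and $\Theta(q'_t)=0$ for some $t\in\mathcal B$.
\end{itemize}

\emph{Step 2: polynomial ground states.} Apply Lemma \ref{L3} to $w$ with $\kappa=c/4$, and put
\[
\sigma_t:=\frac{P'}{MP}+\frac{Z_t'}{M'Z_t}.
\]
Then $\|x\sigma_t-w_t\|<\tau$. Taking $\tau$ small, we get $\|c+G(x\sigma_t)-q_t\|<\tau_0/3$ on $\mathcal B$. From now on $P$ and $M$ are fixed.

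Let $n$ be a large multiple of $2MM'$. Let $K$ be the least even integer with $K\ge n\sqrt{1+c}$, and let $\lambda=K(K+1)$. The polynomials
\[
f_t:=P^{\,n/M}Z_t^{\,n/M'},\qquad t\in\mathcal B,
\]
are admissible. Since $\sqrt{1+c}\ge1+\frac25c$ for $0<c<1$, they satisfy
\[
\deg f_t\le\Big(\frac c4+\frac c{20}\Big)n\le K-n .
\]
Moreover $f_t'/f_t=n\sigma_t$ and $f_t''/f_t=n^2\sigma_t^2+n\sigma_t'$, so \eqref{Q} gives
\[
\cQ_{n,\lambda}[f_t]=\frac{\lambda-n(n+1)}{n^2}+G(x\sigma_t)+\frac{(1-x^2)\sigma_t'-2x\sigma_t}{n}.
\]
As $n\to\infty$ the first term tends to $c$. The last term tends to $0$ in $\cA$, uniformly in $t$, because $P$ and the $Z_t$ are bounded away from zero on $D$. We fix $n$, larger than all the $n_l$, such that $\|\cQ_{n,\lambda}[f_t]-q_t\|<2\tau_0/3$ on $\mathcal B$. In particular $\cQ_{n,\lambda}[f_t]\in\cU$.

\emph{Step 3: splitting.} Now $\lambda$ is fixed. Apply Proposition \ref{P1} to $\mathcal F=\{f_t:t\in\mathcal B\}$ with $N=\lceil\Phi(\lambda)\rceil$. For small $\e>0$, the continuous family $q'_t:=\cQ_{n,\lambda}[f_t+\e T]$ lies in $\mathcal O(n,K,N)$ and satisfies the hypothesis of $(*)$. By \eqref{fit}, $\Lambda_n(q_t')=\lambda$ for every $t$. It remains to take $q^*=q'_t$ with $t$ given by $(*)$.
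\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s5}

\begin{proof}[Proof of Theorem \ref{T1}]
By scaling, and after changing $\Phi$ accordingly, we may assume that the round metric is $g_0$. Choose a small positive constant $q^0$ and an open ball $\mathcal V_0\subset\cA$ around it such that $\overline{\mathcal V}_0\subset\cU$ and $g_q$ lies in the given neighborhood of $g_0$ for all $q\in\overline{\mathcal V}_0$.

Applying Proposition \ref{P2} repeatedly, we obtain even integers $n_1<n_2<\cdots$ and $K_k\ge n_k$, points $q^k$, and open balls $\mathcal V_k$ centered at $q^k$ of radius less than $1/k$, such that
\[
\overline{\mathcal V}_k\subset\mathcal V_{k-1}\cap\mathcal O(n_k,K_k,N_k),\qquad\Lambda_{n_l}(q^k)=\lambda_l\quad\hbox{for }l\le k .
\]
Here $\lambda_k=K_k(K_k+1)$ and $N_k=\lceil\Phi(\lambda_k)\rceil$, and we have used that $\mathcal O(n_k,K_k,N_k)$ is open. The sequence $q^k$ converges in $\cA$ to a point $q$ that belongs to every $\overline{\mathcal V}_k$. By continuity, $\Lambda_{n_k}(q)=\lambda_k$ for all $k$. We take the real-analytic metric $g:=g_q$.

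Fix $k$, drop it from the notation, and write $h=h_{n,q}$. Let $E$ be the span of $h\cos n\psi$, $h\sin n\psi$ and the spherical harmonics of degree $K$. All elements of $E$ solve \eqref{E} with the same $\lambda$. The $N$-rich pairs form a nonempty open subset of $E\times E$.

We check that almost every element of $E$ is a Morse function having $0$ as a regular value. By rotation invariance, the spherical harmonics of degree $K$ have no common zero, and their differentials span every cotangent space of $\Sp^2$. The first fact and the parametric transversality theorem give the regular value. On $\{|x|<1\}$ we have $\partial_\psi(he^{in\psi})\ne0$, so the differentials of the elements of $E$ span every cotangent space of $\Sp^3$ there. By transversality again, almost every element has only nondegenerate critical points in $\{|x|<1\}$. On the two circles $x=\pm1$ the differential of $he^{in\psi}=(2z_1z_2)^nf_{n,q}$ vanishes. So there are no critical points on these circles, provided that the spherical harmonic component is not critical at a pole, which holds almost everywhere in $E$.

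We may thus choose an $N$-rich pair $(u,v)\in E\times E$ of Morse functions such that $0$ is a regular value of $u$. Property R1) gives a).

To prove b), let $Z=\{u=0\}$. The linking number is a bilinear pairing between $H_1(\{u>0\};\mathbb Q)$ and $H_1(\{u<0\};\mathbb Q)$. By R2), both spaces have dimension at least $N$. The Mayer--Vietoris sequence of $\Sp^3$ gives
\[
H_1(Z;\mathbb Q)\cong H_1(\{u>0\};\mathbb Q)\oplus H_1(\{u<0\};\mathbb Q).
\]
Hence $b_1(Z)\ge2N$, that is, $Z$ has total genus at least $N$.

Finally, the functions $\sin^K\theta\,\sin K\varphi$ and $h\sin n\psi$ belong to $E$ and vanish on the segment $\varphi=\psi=0$ of $\mathcal R$. On this segment their differentials are nonzero multiples of $d\varphi$ and $d\psi$. Together with R3), this proves c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Apply Theorem \ref{T1} with $\Phi(\cdot+d)$ in place of $\Phi$, and take the Riemannian product of $(\Sp^3,g)$ with $(\R/2\pi\mathbb Z)^{d-3}$, with coordinates $t_i$. The eigenfunction $v_k\prod_i\cos t_i$ has eigenvalue $\lambda_k+d-3$. The maxima in a) give nondegenerate maxima of it at $t=0$. They lie in distinct components of the set where it exceeds $1$, since these components are contained in $\{v_k>1\}\times(-\frac\pi2,\frac\pi2)^{d-3}$. The nodal set of the eigenfunction $u_k$ is the product of the surface in b) with a torus. For the common zeros, adjoin the functions $\sin t_i$ to the three functions in c). The corollary holds with the numbers $\lambda_k+d$.
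\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s6}

Here too we cancel one eigenfunction along a circle by means of others, up to a tiny and highly oscillating remainder. On $(\R/2\pi\mathbb Z)^2$ we take the metric $dx^2+e^{2r(x)}dy^2$, for which
\[
-\Delta=L_r-e^{-2r}\partial_y^2,\qquad L_r:=-\partial_x^2-r'\partial_x .
\]
For $2\pi$-periodic functions and $s=0,1$ we use the Banach algebra norms
\[
\|f\|_s:=\sum_{p\in\mathbb Z}|\hat f(p)|(1+|p|)^se^{|p|}.
\]
Let $\cE$ be the space of real even functions with $\|f\|_1<\infty$, all of which are analytic. Let $\cE_0$ be the subspace of functions with mean zero. With $e_j=\cos jx$ we have $\|e_j\|_s=(1+j)^se^j$ and $\|\sum c_je_j\|_s=\sum|c_j|\,\|e_j\|_s$.

\begin{lemma}\label{L4}
Let $r\in\cE_0$ with $\|r\|_1<\frac1{20}$. The Neumann eigenvalues $\mu_0<\mu_1<\cdots$ of $L_r$ on $[0,\pi]$ satisfy $|\mu_j-j^2|\le j/5$. The eigenfunctions $\phi_j\in\cE$, with $\phi_0=1$, can be normalized so that $W_r:e_j\mapsto\phi_j$ extends to an invertible operator on $\cE$ that depends analytically on $r$, with $W_0=I$.
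\end{lemma}
\begin{proof}
Let $\pi_j(f)$ be the coefficient of $e_j$ in $f$. Define $R_je_p=e_p/(p^2-j^2)$ for $p\neq j$, and $R_je_j=0$. For $j\ge1$ and $p\ne j$ we have $|p^2-j^2|\ge p+j$. Hence
\[
\|R_jf\|_1\le\|f\|_0,\qquad\|R_jf\|_1\le\|f\|_1/j .
\]
For $\phi=e_j+X$ with $\pi_j(X)=0$, the equation $L_r\phi=(j^2+\nu)\phi$ is equivalent to
\[
\nu=-\pi_j(r'\phi'),\qquad X=R_j(r'\phi'+\nu X).
\]
On the ball $\|X\|_1\le\|e_j\|_1$ the first formula gives $|\nu|\le e^{-j}\|r\|_1\|\phi\|_1\le4j\|r\|_1$. After substituting $\nu$, the right side of the second formula has norm at most $6\|r\|_1\|e_j\|_1$, and its Lipschitz constant in $X$ is at most $7\|r\|_1$. These bounds also hold for complex-valued $r$. So there is a unique fixed point $X_j$, which is holomorphic in $r$ and real for real $r$.

Set $\phi_j=e_j+X_j$. Then $\|W_r-I\|\le6\|r\|_1<1$. Being uniformly bounded and holomorphic on each $e_j$, the operator $W_r$ is holomorphic in $r$. Since it is invertible, the $\phi_j$ are complete in $L^2(0,\pi)$, so they are all the Neumann eigenfunctions. The bound $|\nu|\le j/5$ shows that they are listed in increasing order.
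\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For small $r\in\cE_0$ we solve
\[
L_r\omega+e^{-2r}\omega=\kappa\,\omega,\qquad\omega=1+X,\quad X\in\cE_0 .
\]
This is equivalent to $\kappa=\pi_0(e^{-2r}\omega-r'X')$ and $X=R_0\big(r'X'+(\kappa-e^{-2r})\omega\big)$. After substituting $\kappa$, the last right side vanishes identically when $r=0$. The implicit function theorem gives a solution that is analytic in $r$, with $\omega>0$ and $\kappa<2$. Thus $\omega(x)\cos y$ is an eigenfunction with eigenvalue $\kappa$. Consider the analytic map
\[
\Xi(r):=W_r^{-1}(L_r\omega)=W_r^{-1}\big((\kappa-e^{-2r})\omega\big).
\]
The functions $L_r\omega$ and $\phi_j$, $j\ge1$, have integral zero against $e^r\,dx$. So $\Xi$ takes values in $\cE_0$. Since $\kappa=1+O(\|r\|_1^2)$, we have $\Xi(0)=0$ and $d\Xi(0)=2I$. Therefore the image of $\Xi$ contains a neighborhood of $0$ in $\cE_0$.

Choose integers $1\le j_1<j_2<\cdots$ with $j_{k+1}\ge\Phi(\lambda_k)$, where $\lambda_k:=2j_k^2$. Choose $\gamma_k>0$ so small that $\sum_k\gamma_ke_{j_k}=\Xi(r)$ for some $r$. For this $r$,
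\[
\omega=c_0+\sum_{i\ge1}\frac{\gamma_i}{\mu_{j_i}}\,\phi_{j_i}
\]
with a constant $c_0$. Let $F_k:=\sum_{i>k}\gamma_i\mu_{j_i}^{-1}\phi_{j_i}$. The function
\[
w_k:=\omega\cos y-c_0-\sum_{i\le k}\frac{\gamma_i}{\mu_{j_i}}\,\phi_{j_i}=F_k(x)-\omega(x)(1-\cos y)
\]
is a combination of eigenfunctions with eigenvalues at most $\lambda_k$.

The analytic function $F_k$ is not identically zero, and it is orthogonal in $L^2\big((0,\pi),e^rdx\big)$ to every $\phi_j$ with $j<j_{k+1}$. Sturm's theorem (see \cite{bh}) says that a nontrivial combination of $\phi_0,\dots,\phi_m$ has at most $m$ zeros in $(0,\pi)$, counted with multiplicity. Suppose that $F_k$ changed sign at only $m<j_{k+1}$ points of $(0,\pi)$. A nontrivial combination of $\phi_0,\dots,\phi_m$ vanishing at these points would change sign exactly there, so it could not be orthogonal to $F_k$.

Hence $F_k$ changes sign at least $j_{k+1}$ times in $(0,\pi)$. By evenness, $\{F_k>0\}$ has at least $j_{k+1}$ components on the circle. The projection $(x,y)\mapsto x$ maps $\{w_k>0\}$ onto $\{F_k>0\}$. So $w_k$ has at least $j_{k+1}\ge\Phi(\lambda_k)$ nodal domains.
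\end{proof}

\end{document}
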